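\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\title[Equidistribution of random diffeomorphisms]{Quantitative equidistribution of uniformly expanding random diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

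\begin{document}

\begin{abstract}
We study random walks by finitely many volume-preserving diffeomorphisms of a closed manifold that expand, on average, all proper tangent planes. We prove that such a walk carries every measure to the volume, up to an error that is a power of the largest mass the measure gives to a small ball. As applications, every ergodic stationary measure is finitely supported or equal to the volume, and every infinite orbit equidistributes. This holds in all dimensions, with no further assumption on the Lyapunov exponents. The proof linearizes the dynamics scale by scale, and rests on a convexity property of multiscale $L^q$ energies.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Stationary measures and orbit closures}

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$, whose volume $\vol$ has total mass $1$. Let $\nu$ be a finitely supported probability measure on the group of $C^\infty$ diffeomorphisms that preserve $\vol$. We write $\Gamma$ for the semigroup generated by $\supp\nu$, and $\nu^n$ for the $n$-th convolution power. A probability measure $\eta$ on $M$ is \emph{stationary} if it equals $\nu*\eta=\int g\eta\,d\nu(g)$.

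We call $\nu$ \emph{uniformly expanding} if there is $N_0$ such that
\begin{equation}\label{eq:UE}
\int\log\Jac(D_xg|V)\,d\nu^{N_0}(g)\ge1
\end{equation}
for all $x\in M$ and all subspaces $\{0\}\ne V\subsetneq T_xM$. Here $\Jac(D_xg|V)$ is the factor by which $D_xg$ multiplies volume in $V$. The condition is $C^1$-open, and every $M$ carries examples \cite{ES}. A central problem in smooth random dynamics is whether \eqref{eq:UE} alone forces the rigidity known for random walks on homogeneous spaces, and whether that rigidity comes with a rate.

In the homogeneous setting the basic results are those of Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM} and of Benoist and Quint \cite{BQ11}. Rates for simple groups were obtained by B\'enard and He \cite{BH24,BH25}. For diffeomorphisms of surfaces, stationary measures were classified by Brown and Rodriguez Hertz \cite{BRH17}, and Chung \cite{Chung} deduced that orbits are finite or dense. Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFR} extended the classification to higher dimensions under additional hypotheses on the Lyapunov spectrum, such as the absence of zero exponents or uniform gaps. The arguments of \cite{BRH17,Chung,BEFR} give no rate. Recent work on the dimension of stationary measures \cite{BRH26,BL} also assumes nonzero exponents. For initial measures with a density, mixing has been studied by DeWitt and Dolgopyat \cite{DD} and by DeWitt, Dolgopyat and Zhang \cite{DDZ}.

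We show that no additional hypothesis is needed.

\begin{theorem}\label{thm:rigid}
Let $\nu$ be uniformly expanding.
\begin{enumerate}[\rm(i)]
\item Every ergodic stationary measure is either $\vol$ or the uniform measure on a finite $\Gamma$-orbit.
\item Every closed $\Gamma$-invariant subset of $M$ is finite or equal to $M$.
\item If $\Gamma x$ is infinite, then $\nu^n*\delta_x\to\vol$ weakly.
\end{enumerate}
\end{theorem}

Compared with the results above: (a) zero exponents are allowed, (b) no gaps between exponents are required, (c) part (iii) needs no averaging over $n$, and (d) the theorem follows from a quantitative statement, to which we now turn.

\subsection{Equidistribution with a polynomial error}

Let $W$ be the Wasserstein distance, defined by testing against $1$-Lipschitz functions. For a probability measure $\eta$ on $M$ and $0<\rho<1$, put
\[
\beta_\eta(\rho)=\max\Big\{\rho,\ \sup_x\eta(B(x,\rho))\Big\}.
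\]

\begin{theorem}\label{thm:main}
Let $\nu$ be uniformly expanding. There are $C,c>0$ such that, for all $\eta$ and $\rho$,
\[
W(\nu^n*\eta,\vol)\le C\beta_\eta(\rho)^c\qquad\text{whenever } n\ge C\log(1/\rho).
\]
\end{theorem}

\begin{remark}
Non-concentration is assumed at one scale only. If $\eta$ satisfies a Frostman condition with any positive exponent, then $\nu^n*\eta$ converges to $\vol$ exponentially fast. The shape of the estimate cannot be improved. A measure on a ball of radius $\sqrt\rho$ needs time comparable to $\log(1/\rho)$ to spread. For linear maps of a torus, the $Q^d$ rational points with denominator $Q$ stay at distance comparable to $1/Q$ from $\vol$.
\end{remark}

\begin{remark}
The constants come from a compactness argument and are not explicit. For a point mass, the rate depends on how quickly the first steps of the walk spread it out, and we do not estimate this.
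\end{remark}

The main step is to show that the walk raises any positive dimension to nearly $d$. For $0<\theta\le1$ let
\[
S_t(\eta)=\int\eta(B(x,e^{-t}))^\theta\,d\eta(x).
\]

\begin{theorem}\label{thm:dim}
Let $\nu$ be uniformly expanding, and let $0<\e<1$. There are $\theta,c\in(0,1]$ and $C>0$ such that, for all $\eta$ and $\rho$,
\[
\int S_t(g\eta)\,d\nu^n(g)\le Ce^{-\theta(d-\e)t}
\]
whenever $n\ge C\log(1/\rho)$ and $0\le t\le c\log(1/\beta_\eta(\rho))$. Here the diffeomorphisms need only be $C^1$.
\end{theorem}

\subsection{Strategy of proof and a convexity property of energies}

The passage from positive dimension to high dimension, and then to equidistribution, is the scheme of \cite{BFLM,BH24}. To raise the dimension we use the idea behind Shmerkin's nonlinear projection theorem \cite{Sh}, which builds on \cite{HS}. The measure is cut into pieces on which the nonlinear map is affine at the relevant resolution, a linear theorem is applied to each piece, and the results are added over pieces and scales. The gain comes from windows of scales in which a piece has a Frostman exponent strictly between $0$ and $d$.

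In \cite{Sh} the windows are chosen combinatorially, and the linear theorem is Bourgain's. Its higher rank form \cite{He} asks the random subspaces to avoid Schubert varieties, which \eqref{eq:UE} does not guarantee. We therefore prove a different linear theorem, in which the windows are chosen by a weight. Consider the energy
\[
\int S_t(\eta)\,e^{\alpha\theta t}\,dt .
\]
In Shmerkin's decomposition a separate argument produces an intermediate exponent. Here an identity shows that the local dimension, averaged with this weight, is exactly $\alpha$.

We smooth with a Gaussian and regard the energy as a function of the Euclidean structure. Its second derivative along a geodesic is minus a sum of two terms. The leading term is nonnegative. It vanishes in sufficiently many directions only if $\eta$ looks locally like a point mass or like Lebesgue measure. In that case the other term is positive, because $0<\alpha<d$. Finally, \eqref{eq:UE} gives a Riemannian metric in which the first derivative is negligible on average.

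Several ingredients have precedents. For $\theta=0$, the derivative formulas are those for mutual information in Gaussian channels \cite{GSV,PP}, also familiar from stochastic localization \cite{El}. The alternative between point masses and Lebesgue measure is in the spirit of Hochman's inverse theorem \cite{Ho14}, and we obtain it using limits of magnified measures, as in \cite{HS}. The metric is a discrete analogue of a harmonic metric \cite{Co}.

\subsection{Structure of the paper}

Section \ref{sec:prelim} contains preliminaries. The linear theorem is proved in Section \ref{sec:linear} and transferred to diffeomorphisms in Section \ref{sec:nonlinear}. Theorems \ref{thm:dim} and \ref{thm:main} are proved in Section \ref{sec:proofs}. Section \ref{sec:appl} contains the proof of Theorem \ref{thm:rigid}, a bound for finite orbits, and examples. Appendix \ref{app} recalls the essential spectral gap of \cite{DD}, with a proof.

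\section{Notation and preliminary results}\label{sec:prelim}

\subsection{Notation}

We write $X\lesssim Y$ if $X\le CY$ for a constant $C$, and $X\approx Y$ if $X\lesssim Y\lesssim X$. Balls are closed, and $g\eta$ is the image of $\eta$ under $g$. Matrices carry the Hilbert--Schmidt norm. The standard Gaussian density on $\R^d$ is $\gamma$, and throughout
\[
q=1+\theta.
\]
We fix $L\ge1$ such that all $g\in\supp\nu$ and their inverses are $e^L$-Lipschitz. Applying \eqref{eq:UE} to successive images of $V$ shows that the corresponding integral for $\nu^{jN_0}$ is at least $j$.

\subsection{$L^q$ sums}

We define $S_t$ for finite measures on $\R^d$ by the same formula as on $M$. If $Q$ runs over a grid of cubes of side $e^{-t}$, then
\begin{equation}\label{eq:sums}
S_t(\eta)\approx\sum_Q\eta(Q)^q\approx\|(e^t\eta)*\gamma\|_q^q,
\end{equation}
with constants depending only on $d$. Here $e^t\eta$ is the dilate of $\eta$. Hence $S_t$ changes by at most a bounded factor if $t$ changes by $O(1)$, or if mass is moved by $O(e^{-t})$. The same is true on $M$ for $t\ge0$.

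\subsection{The two-point motion}

The following lemma is standard; compare \cite{Chung}.

\begin{lemma}\label{lem:two}
There are $\kappa\in(0,1]$ and $c>0$ such that, for $x\ne x'$ and $n\ge0$,
\[
\int\dist(gx,gx')^{-\kappa}\,d\nu^n(g)\lesssim e^{-cn}\dist(x,x')^{-\kappa}+1.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:UE} for lines and Taylor's formula, for small $\kappa$ we have $\int|Dg\,v|^{-\kappa}d\nu^{N_0}\le1-\kappa/2$ for all unit vectors $v$. Approximating $g$ by its derivative when $x$ and $x'$ are close gives
\[
\int\dist(gx,gx')^{-\kappa}d\nu^{N_0}\le(1-\kappa/4)\dist(x,x')^{-\kappa}+O(1).
\]
Now iterate.
\end{proof}

\section{A linear contraction theorem}\label{sec:linear}

\subsection{Statement}

A measure on $\R^d$ is \emph{admissible} if it is nonzero and has compact support and bounded density. For $0<\alpha<d$, its \emph{energy} is
\[
\cE(\eta)=\int_\R\|(e^t\eta)*\gamma\|_q^q\,e^{\alpha\theta t}\,dt.
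\]
The integrand decays exponentially in both directions: $\|(e^t\eta)*\gamma\|_q^q$ is bounded, and is $O(e^{-d\theta t})$ as $t\to\infty$. The energy is invariant under isometries, so it is defined on every $d$-dimensional Euclidean space.

\begin{theorem}\label{thm:linear}
Given a compact interval $\mathcal I\subset(0,d)$ and $R,w>0$, there is $\theta\in(0,1)$ with the following property. Let $\pi$ be a probability measure on the symmetric traceless matrices of norm at most $R$. Suppose that $\|\int A\,d\pi\|\le\theta^2$, and that
\begin{equation}\label{eq:ND}
\int\log\big(\Jac(e^A|V)\Jac(e^A|V^\perp)\big)\,d\pi(A)\ge w
\end{equation}
for all subspaces $\{0\}\ne V\subsetneq\R^d$. Then, for all $\alpha\in\mathcal I$ and all admissible $\eta$,
\[
\int\cE(e^A\eta)\,d\pi(A)\le(1-\theta^3)\,\cE(\eta).
\]
\end{theorem}

\subsection{Derivatives of the energy}

For a nonzero measure $\xi$ of at most polynomial growth, put
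\[
p=\xi*\gamma,\qquad s=\nabla\log p,\qquad \Sigma=I+\nabla^2\log p.
\]
Fix $y$, let $x$ have law $\gamma(y-x)\,d\xi(x)/p(y)$, and let $z=y-x$. Then $-s(y)$ is the mean of $z$, $\Sigma(y)$ is its covariance matrix, and $-\nabla\Sigma(y)$ is its third central moment. In particular $\Sigma\ge0$.

A \emph{statistic} is a polynomial $F$ in the entries of $s$, $\Sigma$ and $\nabla\Sigma$. We write $F_\xi$ when the measure needs to be displayed. For admissible $\eta$, let
\[
\la F\ra_\eta=\frac1{\cE(\eta)}\int_\R\int_{\R^d}F\,p^q\,dy\;e^{\alpha\theta t}\,dt,
\]
where $F$ and $p$ are computed for $\xi=e^t\eta$. This is an expectation with respect to a probability measure.

\begin{lemma}\label{lem:moments}
For each statistic $F$ and each finite measure $\xi$, we have $\int|F|p^q\lesssim_F\int p^q$. In particular $\la|F|\ra_\eta\lesssim_F1$, uniformly in $\eta$, $\alpha$ and $\theta$.
\end{lemma}

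\begin{proof}
By Jensen's inequality, $|F|$ is at most a constant times the mean of $1+|z|^k$, for some $k$. Since $(1+|z|^k)\gamma(z)\lesssim_k(\gamma*\gamma)(z)$, we get $|F|p\lesssim p*\gamma$. The inequalities of H\"older and Young now give $\int|F|p^q\lesssim\|p\|_q^\theta\|p*\gamma\|_q\le\|p\|_q^q$.
\end{proof}

\begin{lemma}\label{lem:der}
Let $\eta$ be admissible, let $A$ be symmetric, and put $E(u)=\cE(e^{uA}\eta)$. With brackets taken for $e^{uA}\eta$,
\begin{gather}
\la\tr\Sigma\ra=\alpha,\qquad \la\tr(\Sigma-\Sigma^2)\ra=O(\theta),\label{eq:mean}\\
E'=-\theta E\,\la\tr A\Sigma\ra,\label{eq:first}\\
E''=-\theta E\,\Big(\big\la\|A\Sigma-\Sigma A\|^2\big\ra+\theta\la F_A\ra\Big),\label{eq:second}
\end{gather}
where $F_A$ is the statistic
\[
F_A=(\tr\Sigma-\alpha)\tr(A^2\Sigma)-(\tr A\Sigma)^2+As\cdot\nabla\tr(A\Sigma)-s\cdot\nabla\tr(A^2\Sigma).
\]
\end{lemma}

\begin{proof}
Let $p=(e^{uA}\xi)*\gamma$ with $\xi$ admissible, and denote $\partial_u$ by a dot. We use $z\gamma=-\nabla\gamma$ and $zz^T\gamma=\nabla^2\gamma+I\gamma$. Differentiating under the integral gives
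\[
\dot p/p=-Ay\cdot s-\tr(A\Sigma)-As\cdot s.
\]
Taking the Hessian in $y$, and using $\nabla s=\Sigma-I$, we obtain
\[
\dot\Sigma=A\Sigma+\Sigma A-2\Sigma A\Sigma-(Ay+2As)\cdot\nabla\Sigma-\sum_{i,j}A_{ij}\partial_i\partial_j\Sigma.
\]
Let $F=b+\tr(B\Sigma)$, where $b\in\R$ and $B$ is symmetric. Then $\partial_u\int Fp^q=\int(qF\dot p/p+\dot F)p^q$. To this we add the identity
\[
0=\int(\operatorname{div}v+q\,s\cdot v)\,p^q,\qquad v=FAy+FAs+A\nabla F.
\]
There are no boundary terms, since $p$ has Gaussian tails and the other factors grow at most polynomially. The terms containing $Ay$, $As\cdot s$ or second derivatives of $F$ cancel. What remains is
\begin{equation}\label{eq:master}
\partial_u\int Fp^q=\int\Big[\tr\big(B(A\Sigma+\Sigma A-2\Sigma A\Sigma)\big)-\theta F\tr(A\Sigma)+\theta\,As\cdot\nabla F\Big]p^q.
\end{equation}
By Lemma \ref{lem:moments} and \eqref{eq:sums}, we may apply this to $\xi=e^t\eta$ and integrate against $e^{\alpha\theta t}dt$. The choice $F=1$ gives \eqref{eq:first}. The choice $F=\tr(A\Sigma)$ then gives
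\begin{equation}\label{eq:raw}
-\frac{E''}{\theta E}=\big\la2\tr(A^2\Sigma)-2\tr(A\Sigma A\Sigma)-\theta(\tr A\Sigma)^2+\theta\,As\cdot\nabla\tr(A\Sigma)\big\ra.
\end{equation}

When $A=I$, formula \eqref{eq:master} computes the derivative in $t$. We integrate it by parts against $e^{\alpha\theta t}$. For $F=1$ this gives $\la\tr\Sigma\ra=\alpha$. For $F=\tr(B\Sigma)$ it gives
\begin{equation}\label{eq:scale}
2\big\la\tr(B(\Sigma-\Sigma^2))\big\ra=\theta\big\la(\tr\Sigma-\alpha)\tr(B\Sigma)-s\cdot\nabla\tr(B\Sigma)\big\ra.
\end{equation}
Taking $B=I$ completes the proof of \eqref{eq:mean}. Finally,
\[
2\tr(A^2\Sigma)-2\tr(A\Sigma A\Sigma)=2\tr(A^2(\Sigma-\Sigma^2))+\|A\Sigma-\Sigma A\|^2,
\]
so \eqref{eq:second} follows from \eqref{eq:raw} and from \eqref{eq:scale} with $B=A^2$.
\end{proof}

Since $\Sigma\ge0$ and $\la\tr\Sigma\ra=\alpha$, formula \eqref{eq:first} implies
\begin{equation}\label{eq:lip}
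|\log\cE(e^A\eta)-\log\cE(\eta)|\le\theta d\|A\|.
\end{equation}

\subsection{Proof of Theorem \ref{thm:linear}}

Suppose that the theorem fails. Then there are counterexamples $(\theta_j,\alpha_j,\pi_j,\eta_j)$ with $\theta_j\to0$. We may assume that $\alpha_j\to\alpha\in\mathcal I$ and $\pi_j\to\pi$ weakly. The limit $\pi$ satisfies \eqref{eq:ND}.

Apply Taylor's formula to $E(u)$ on $[0,1]$, and integrate in $A$. By \eqref{eq:first}, the linear term contributes $O(\theta_j^3)\cE(\eta_j)$. Since the conclusion of the theorem fails, \eqref{eq:second} gives
\begin{equation}\label{eq:fail}
\iint_0^1(1-u)\frac{\cE(e^{uA}\eta_j)}{\cE(\eta_j)}\Big\la\|A\Sigma-\Sigma A\|^2+\theta_jF_A\Big\ra_{e^{uA}\eta_j}du\,d\pi_j(A)\le O(\theta_j^2).
\end{equation}
The ratio of energies tends to $1$ uniformly, by \eqref{eq:lip}.

\smallskip
\textbf{Step 1: a limit of magnified measures.} Omit the index $j$ for the moment. Choose $(t,x)$ at random, with law proportional to
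\[
\eta(B(x,e^{-t}))^\theta e^{\alpha\theta t}\,d\eta(x)\,dt.
\]
Let $\xi$ be the image of $\eta$ under $x'\mapsto e^t(x'-x)$, normalized so that $\xi(B(0,1))=1$. Let $Z$ be an independent standard Gaussian vector. For an invertible matrix $g$, write $Fp^q=(Fp^\theta)p$, expand the last factor, and substitute $y=e^tgx+z$. This shows that
\begin{equation}\label{eq:palm}
\la F\ra_{g\eta}=\frac{\E\big[F_{g\xi}(Z)\,(g\xi*\gamma)(Z)^\theta\big]}{\E\big[(g\xi*\gamma)(Z)^\theta\big]}.
\end{equation}

We next bound the growth of $\xi$. Take a grid of cubes $Q$ of diameter $e^{-t}$. For $r\ge1$,
\[
\int\eta(B(x,re^{-t}))\,\eta(B(x,e^{-t}))^{\theta-1}d\eta(x)\le\sum_{\dist(Q,Q')\le re^{-t}}\eta(Q)^\theta\eta(Q')\lesssim r^dS_t(\eta),
\]
by H\"older's inequality and \eqref{eq:sums}. Hence $\E\,\xi(B(0,r))\lesssim r^d$. It follows that
\[
\E\,\omega(\xi)\lesssim1,\qquad\text{where }\omega(\xi)=\int(1+|x|)^{-d-1}d\xi(x).
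\]
For $g$ in a compact set of invertible matrices,
\begin{equation}\label{eq:growth}
e^{-|z|^2}\lesssim(g\xi*\gamma)(z)\lesssim\omega(\xi)(1+|z|)^{d+1}.
\end{equation}
Thus the weight $(g\xi*\gamma)(Z)^\theta$ in \eqref{eq:palm} tends to $1$ in $L^1$ as $j\to\infty$.

The set $\{\xi:\omega(\xi)\le K,\ \xi(B(0,1))\ge1\}$ is vaguely compact, and has probability $1-O(1/K)$ for every $j$. On this set, $F_{g\xi}(z)$ is continuous in $(g,\xi,z)$. Pass to a subsequence along which the random measures converge in law. From now on $\xi$ denotes the limit, which is nonzero and has $\omega(\xi)<\infty$ almost surely. Lemma \ref{lem:moments}, applied to $F^2$, provides uniform integrability. We conclude that
\begin{equation}\label{eq:limit}
\la F\ra_{g\eta_j}\longrightarrow\E\,F_{g\xi}(Z).
\end{equation}
The same argument applies when $g$ and the coefficients of $F$ vary along convergent sequences. So the convergence is uniform on compact sets of these parameters, and the limit is continuous in them.

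\smallskip
\textbf{Step 2: the limit is a point mass or Lebesgue measure.} Let $j\to\infty$ in \eqref{eq:fail}. The term $\theta_jF_A$ disappears, and the remaining integrand is continuous and nonnegative. It therefore vanishes at $u=0$ for every $A\in\supp\pi$. So, almost surely, $\Sigma_\xi(z)$ commutes with every $A\in\supp\pi$, for every $z$.

Let $V$ be an eigenspace of $\Sigma_\xi(z)$. Both $V$ and $V^\perp$ are invariant under all $A\in\supp\pi$, and hence $\Jac(e^A|V)\Jac(e^A|V^\perp)=1$. By \eqref{eq:ND}, $V=\R^d$. Thus $\Sigma_\xi(z)=a(z)I$ for a scalar function $a\ge0$.

Since $\Sigma-I$ is a Hessian, $\partial_ka=\partial_k\Sigma_{ii}=\partial_i\Sigma_{ik}=0$ for $i\ne k$. As $d\ge2$, the function $a$ is a (random) constant, and
\[
\log(\xi*\gamma)(z)=\tfrac12(a-1)|z|^2+\text{an affine function of }z.
\]
By \eqref{eq:growth}, $a\le1$. By \eqref{eq:mean} and \eqref{eq:limit}, $\E\,a=\alpha/d$ and $\E\,a(1-a)=0$. So $a$ equals $1$ with probability $\alpha/d$, and equals $0$ otherwise.

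If $a=0$, a probability measure equivalent to $\xi$ has zero covariance, so $\xi$ is supported at a point. If $a=1$, then \eqref{eq:growth} forces $\xi*\gamma$ to be constant. Taking Fourier transforms shows that $\xi$ is a multiple of Lebesgue measure. In both cases, $\Sigma_{g\xi}\equiv aI$ for \emph{every} invertible $g$.

\smallskip
\textbf{Step 3: the second order term.} By Step 2, for traceless $A$ and all $g$,
\[
\E\,(F_A)_{g\xi}(Z)=\E\,[(da-\alpha)a]\,\|A\|^2=\frac{\alpha(d-\alpha)}d\|A\|^2.
\]
Discard the nonnegative commutator term in \eqref{eq:fail}, divide by $\theta_j$, and let $j\to\infty$. We obtain
\[
\frac{\alpha(d-\alpha)}{2d}\int\|A\|^2\,d\pi(A)\le0.
\]
So $\pi=\delta_0$, which contradicts \eqref{eq:ND}. \qed

\section{Balanced metrics and multiscale linearization}\label{sec:nonlinear}

\subsection{Balanced metrics}

Let $Y_x$ be the space of inner products on $T_xM$ that have the same volume element as the given one, which we call $o_x$. This is the symmetric space $\mathrm{SL}_d(\R)/\mathrm{SO}_d$, a Hadamard manifold. For $y\in Y_x$, every other point has the form $z=y(e^A\cdot,e^A\cdot)$, with $A$ traceless and $y$-symmetric. We write $A=\log_yz$, and $\dist(y,z)=\|A\|$. A volume-preserving diffeomorphism $g$ induces isometries $g^*:Y_{gx}\to Y_x$.

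We use the following facts about barycenters \cite{St}. A finitely supported probability measure $\mu$ on $Y_x$ has a unique barycenter $y$. It satisfies $\int\log_yz\,d\mu(z)=0$, and it is a $1$-Lipschitz function of $\mu$ in the Wasserstein distance. For every point $o$,
\begin{equation}\label{eq:bar}
\begin{gathered}
\dist(o,y)\le\int\dist(o,z)\,d\mu,\\
\dist(o,y)^2+\int\dist(y,z)^2d\mu\le\int\dist(o,z)^2d\mu.
\end{gathered}
\end{equation}

We also need the Busemann functions of $Y_x$; see \cite[Chapters II.8 and II.10]{BrH}. Let $H$ be traceless of norm $1$, with eigenvalues $h_1\ge\dots\ge h_d$. Let $V_k$ be spanned by the first $k$ eigenvectors. The Busemann function of the ray $o(e^{-uH}\cdot,e^{-uH}\cdot)$, $u\ge0$, normalized to vanish at $o$, is
\begin{equation}\label{eq:bus}
b(z)=\sum_{k<d}(h_k-h_{k+1})\log\frac{\text{$z$-volume on }V_k}{\text{$o$-volume on }V_k}.
\end{equation}
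Its coefficients are nonnegative, and their sum is $h_1-h_d\ge d^{-1/2}$.

\begin{lemma}\label{lem:metric}
Given $K>0$ there is $D=D(K,d)$ with the following property. Let $m$ be a finitely supported probability measure on volume-preserving $C^1$ diffeomorphisms. Suppose that, for all $x$ and all $\{0\}\ne V\subsetneq T_xM$,
\[
\int\log\Jac(D_xg|V)\,dm\ge1,\qquad\int\dist(o_x,g^*o_{gx})^2\,dm\le K^2.
\]
Then for each $\lambda\in(0,1/2]$ there is a continuous section $x\mapsto y_x\in Y_x$ such that
\[
\dist(o_x,y_x)\le D,\qquad\Big\|\int\log_{y_x}(g^*y_{gx})\,dm(g)\Big\|\le2\lambda D\qquad(x\in M).
\]
\end{lemma}

\begin{proof}
Send a continuous section $y$ to the section whose value at $x$ is the barycenter of
\[
\lambda\delta_{o_x}+(1-\lambda)\int\delta_{g^*y_{gx}}\,dm(g).
\]
This map contracts the uniform distance by the factor $1-\lambda$. Let $y$ be its fixed point, and let $\Delta=\max_x\dist(o_x,y_x)$. The barycenter equation gives the second estimate with $\Delta$ in place of $D$. It remains to bound $\Delta$ in terms of $K$ and $d$.

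Fix $x$ where the maximum is attained. Put $o=o_x$, $z_g=g^*y_{gx}$ and $\zeta_g=g^*o_{gx}$, so that $\dist(\zeta_g,z_g)\le\Delta$. The two inequalities in \eqref{eq:bar} give
\begin{gather}
\int\big(\dist(\zeta_g,z_g)-\dist(o,z_g)\big)\,dm\le0,\label{eq:drift}\\
\int\dist(y_x,z_g)^2\,dm\le2\big((\Delta+K)^2-\Delta^2\big).\label{eq:var}
\end{gather}
Let $b$ be the Busemann function of the ray from $o$ through $y_x$. Suppose $\Delta\to\infty$ with $K$ fixed. By \eqref{eq:var}, $\dist(y_x,z_g)\le\Delta^{2/3}$ outside a set of $m$-measure $o(1)$. For such $g$, the point $z_g$ is far from $o$, in a direction that makes an angle $o(1)$ with the ray. Hence the integrand in \eqref{eq:drift} is $b(\zeta_g)+o(1)$, uniformly for $\zeta_g$ in any ball of fixed radius about $o$.

Both this integrand and $b(\zeta_g)$ are bounded in absolute value by $\dist(o,\zeta_g)$, whose second moment is at most $K^2$. Therefore $\int b(\zeta_g)\,dm\le o(1)$. On the other hand, \eqref{eq:bus} and the first hypothesis give $\int b(\zeta_g)\,dm\ge d^{-1/2}$. So $\Delta$ is bounded.
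\end{proof}

\subsection{The derivative cocycle}

\begin{prop}\label{prop:cocycle}
Let $\mathcal I\subset(0,d)$ be a compact interval. There are $\theta\in(0,1)$, $c>0$ and arbitrarily large integers $N$ such that
\[
\int\cE(D_xg\,\eta)\,d\nu^N(g)\le e^{-cN}\cE(\eta)
\]
for all $x\in M$, all $\alpha\in\mathcal I$ and all admissible $\eta$ on $T_xM$.
\end{prop}

\begin{proof}
Let $K_0$ bound $\dist(o_x,g^*o_{gx})$ for $x\in M$ and $g\in\supp\nu^{N_0}$, and let $D=D(\sqrt2K_0,d)$. Fix an integer $J\ge2\sqrt dD+2$, and put
\[
w=J^{-2},\qquad m=(1-w)\nu^{N_0}+w\nu^{JN_0}.
\]
Then $m$ satisfies the hypotheses of Lemma \ref{lem:metric} with $K=\sqrt2K_0$. Let $\theta$ be given by Theorem \ref{thm:linear} for $\mathcal I$, $w$ and $R=JK_0+2D$. Only now choose $\lambda$ with $2\lambda D\le\theta^2$, and take the metric $y$ from Lemma \ref{lem:metric}.

In the metric $y$, the derivative $D_xg$ is $e^A$ followed by an isometry, where $A=\log_{y_x}(g^*y_{gx})$. Let $\pi$ be the law of $A$ under $m$. Then $\|A\|\le R$ on $\supp\pi$, and $\|\int A\,d\pi\|\le\theta^2$.

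The integrand in \eqref{eq:ND} is always nonnegative, because $\Jac(e^A|V)\Jac(e^A|V^\perp)\ge\det e^A=1$. Passing from $o$ to $y$ changes each $\log\Jac$ by at most $2\sqrt dD$. So the integral of $\log\Jac(e^A|V)$ with respect to $\nu^{JN_0}$ is at least $1$, for every proper $V\neq\{0\}$. This proves \eqref{eq:ND}.

Theorem \ref{thm:linear} thus applies at every point. We iterate it $k$ times and return to the metric $o$ using \eqref{eq:lip}. This gives
\[
\int\cE(D_xg\,\eta)\,dm^k(g)\lesssim(1-\theta^3)^k\cE(\eta).
\]
The measure $m^k$ is a convex combination of $k+1$ powers $\nu^N$ with $k\le N\le JN_0k$. One of these has weight at least $1/(k+1)$. It satisfies the claim if $k$ is large.
\end{proof}

\subsection{Linearization at each scale}

We now apply Proposition \ref{prop:cocycle} to small pieces of a measure on $M$.

\begin{prop}\label{prop:step}
Let $\mathcal I\subset(0,d)$ be a compact interval. There are $\theta\in(0,1)$, $N\ge1$ and $t_0\ge\ell\ge1$ such that, for all $\alpha\in\mathcal I$, all $t\ge t_0$ and all probability measures $\eta$ on $M$,
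\[
\int S_t(g\eta)\,d\nu^N(g)\le\frac{e^{-1}}{2\ell}\int_{-\ell}^\ell e^{\alpha\theta\tau}S_{t+\tau}(\eta)\,d\tau.
\]
\end{prop}

\begin{proof}
Take $\theta$ and $N$ from Proposition \ref{prop:cocycle}, and let $\ell=LN$. Implicit constants may depend on $\theta$ and $\mathcal I$, but not on $N$. The threshold $t_0$ may depend on $N$.

Cover $M$ by balls $B_i=B(x_i,e^{\ell-t})$ whose doubles $2B_i$ have bounded overlap. If $x\in B_i$ and $g\in\supp\nu^N$, then $g^{-1}B(gx,e^{-t})\subset2B_i$. Therefore
\[
S_t(g\eta)\le\sum_iS_t\big(g(\eta|_{2B_i})\big).
\]
We may ignore the indices with $\eta(2B_i)=0$. Let $\eta_i$ be the image of $\eta|_{2B_i}$ in the chart $e^t\exp_{x_i}^{-1}$. It lives on $B(0,2e^\ell)\subset T_{x_i}M$. Let $\tilde\eta_i$ be its convolution with the uniform probability measure on $B(0,e^{-\ell})$. This measure is admissible.

Use the chart $e^t\exp_{gx_i}^{-1}$ in the image. If $t_0$ is large, both exponential maps are $2$-bi-Lipschitz on the relevant balls, and $g$ differs from $D_{x_i}g$ by at most $1$ on $B(0,2e^\ell)$. Also $D_{x_i}g$ maps $B(0,e^{-\ell})$ into the unit ball. By \eqref{eq:sums} and the observation following it,
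\[
S_t\big(g(\eta|_{2B_i})\big)\lesssim S_0(D_{x_i}g\,\tilde\eta_i)\lesssim\cE(D_{x_i}g\,\tilde\eta_i).
\]

Only the window of scales $|\tau|\le\ell$ matters in the energy of $\tilde\eta_i$. Indeed, by the size of the support and the bound on the density,
\[
S_\tau(\tilde\eta_i)\lesssim\begin{cases}S_{-\ell}(\eta_i)&\text{if }\tau\le-\ell,\\ S_\tau(\eta_i)&\text{if }|\tau|\le\ell,\\ e^{-d\theta(\tau-\ell)}S_\ell(\eta_i)&\text{if }\tau\ge\ell.\end{cases}
\]
Since $\alpha$ is bounded away from $0$ and $d$, we get $\cE(\tilde\eta_i)\lesssim\int_{-\ell}^\ell e^{\alpha\theta\tau}S_\tau(\eta_i)\,d\tau$. By bounded overlap, $\sum_iS_\tau(\eta_i)\lesssim S_{t+\tau}(\eta)$. Proposition \ref{prop:cocycle} now yields
\[
\int S_t(g\eta)\,d\nu^N(g)\lesssim e^{-cN}\int_{-\ell}^\ell e^{\alpha\theta\tau}S_{t+\tau}(\eta)\,d\tau,
\]
and it suffices to take $N$ large.
\end{proof}

\section{Proof of main results}\label{sec:proofs}

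\subsection{Proof of Theorem \ref{thm:dim}}

Apply Proposition \ref{prop:step} with $\mathcal I=[\kappa,d-\e]$, where $\kappa$ comes from Lemma \ref{lem:two}. Write
\[
\beta=\beta_\eta(\rho),\qquad T=\log(1/\beta)\le\log(1/\rho),\qquad U(n,t)=\int S_t(g\eta)\,d\nu^n(g).
\]
Fix any $n\ge C_1\log(1/\rho)$, where $C_1$ is a large constant. The pairs at distance at most $\rho$ have $(\eta\times\eta)$-measure at most $\beta$. For any other pair, Lemma \ref{lem:two} shows that $\dist(gx,gx')\le e^{-t}$ with probability $O(e^{-\kappa t})$. By Jensen's inequality,
\[
U(n,t)\le\big(\beta+O(e^{-\kappa t})\big)^\theta\le Ke^{-\theta\kappa t}\qquad(0\le t\le T)
\]
for a constant $K$, which we take to be at least $e^{\theta dt_0}$.

Put $T_j=T-j\ell$ and $\alpha_0=\kappa$. While $T_j>0$, let
\[
\alpha_{j+1}=\min\Big\{d-\e,\ \alpha_j+\frac1{\theta T_j}\Big\}.
\]
We claim that
\begin{equation}\label{eq:induct}
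U(n+jN,t)\le Ke^{-\theta\alpha_jt}\qquad(0\le t\le T_j).
\end{equation}
This holds for $j=0$. It also holds for all $j$ when $t\le t_0$, since $U\le1$. Suppose it holds for $j$, and let $t_0\le t\le T_{j+1}$. Apply Proposition \ref{prop:step} with $\alpha=\alpha_j$ to each measure $g\eta$, and average with respect to $\nu^{n+jN}$. This gives
\[
U(n+(j+1)N,t)\le e^{-1}Ke^{-\theta\alpha_jt}\le Ke^{-\theta\alpha_{j+1}t},
\]
which proves the claim.

Let $c=e^{-\theta d\ell}/2$. If $cT<2\ell$, the range of $t$ in the theorem is bounded and there is nothing to prove. Otherwise choose $j$ with $cT\le T_j\le2cT-\ell$. Then
\[
\sum_{i<j}\frac1{\theta T_i}\ge\frac1{\theta\ell}\log\frac{T+\ell}{T_j+\ell}\ge d,
\]
so $\alpha_j=d-\e$. Since $jN\le(N/\ell)\log(1/\rho)$, and $n\ge C_1\log(1/\rho)$ was arbitrary, the theorem follows from \eqref{eq:induct}. \qed

\subsection{From high dimension to decay}

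Let $P\varphi(x)=\int\varphi(gx)\,d\nu(g)$, and let $\|\varphi\|_{\Lip}$ be the sum of the supremum norm and the Lipschitz constant. We write $\eta(\varphi)=\int\varphi\,d\eta$.

\begin{lemma}\label{lem:end}
Given $K,b>0$ there are $C,c>0$ with the following property. Suppose that $\|\varphi\|_{\Lip}\le K$, and that $\|P^m\varphi\|_2\le Ke^{-bm}$ for all $m\ge0$. Then, for all $\eta$ and $\rho$,
\[
|\eta(P^n\varphi)|\le C\beta_\eta(\rho)^c\qquad\text{whenever } n\ge C\log(1/\rho).
\]
\end{lemma}

\begin{proof}
We may assume $b<L$. Apply Theorem \ref{thm:dim} with $\e=b/(2L)$, and take the largest $t$ it allows. Let $r=e^{-t}$ and $m=\lfloor t/(2L)\rfloor$. If $C$ is large, that theorem applies at time $n-m$.

Let $f$ be the density obtained from $\nu^{n-m}*\eta$ by spreading the mass at each $x$ uniformly over $B(x,r)$. By convexity and \eqref{eq:sums},
\[
\|f\|_q^q\lesssim r^{-d\theta}\int S_t(g\eta)\,d\nu^{n-m}(g)\lesssim e^{\theta\e t}.
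\]
Thus $\|f\|_q\lesssim e^{\e t/q'}$, where $q'=q/\theta\ge2$ is the conjugate exponent. Interpolation between $L^2$ and $L^\infty$ gives $\|P^m\varphi\|_{q'}\lesssim e^{-2bm/q'}$. Since $P^m\varphi$ has Lipschitz constant $O(e^{Lm})$,
\[
|\eta(P^n\varphi)|\lesssim re^{Lm}+\|f\|_q\|P^m\varphi\|_{q'}\lesssim e^{-t/2}+e^{-bt/(2Lq')}.
\]
The right-hand side is bounded by a constant times a power of $\beta_\eta(\rho)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By Proposition \ref{prop:gap} there are $k\ge1$, $b>0$ and a finite measurable partition of $M$ whose conditional expectation $\Pi$ satisfies
\begin{equation}\label{eq:gap}
\|P^{km}\varphi-\Pi\varphi\|_2\lesssim e^{-bkm}\|\varphi\|_{\Lip}\qquad(m\ge0).
\end{equation}
It suffices to show that the partition is trivial modulo null sets. Indeed, $P$ is a contraction of $L^2$, so Lemma \ref{lem:end} then applies to $\varphi-\vol(\varphi)$ for every $1$-Lipschitz $\varphi$. Ergodicity results of this kind are obtained in \cite{DDZ}; the following argument is independent of them.

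Suppose that some element $X$ of the partition has $0<\vol(X)<1$. Since $\Pi$ has finite rank, there is a smooth $\varphi$ with $\|\Pi\varphi-1_X\|_\infty\le1/4$. By \eqref{eq:gap}, Lemma \ref{lem:end} applies to $P^k\varphi-\varphi$.

Let $\eta$ be a probability measure with bounded density such that
\begin{equation}\label{eq:frost}
\eta(B(x,\rho))\le K\rho\qquad\text{for all }x\text{ and }\rho.
\end{equation}
Taking $\rho=e^{-km/C}$ in Lemma \ref{lem:end}, we see that $|\eta(P^{k(m+1)}\varphi)-\eta(P^{km}\varphi)|$ is exponentially small in $m$. By \eqref{eq:gap}, the sequence $\eta(P^{km}\varphi)$ converges to $\eta(\Pi\varphi)$. Hence
\begin{equation}\label{eq:unif}
|\eta(P^{km}\varphi)-\eta(\Pi\varphi)|\lesssim_{K,\varphi}e^{-cm}.
\end{equation}
The implicit constant does not depend on the bound for the density.

We now construct two such measures that are close to each other, one on $X$ and one on its complement. As $M$ is connected, there is a coordinate cube in which $X$ has neither zero nor full measure. So in one of the coordinate directions there is a positive measure set of lines on which $1_X$ is not almost everywhere constant.

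Let $f_r(z)$ be the proportion of $X$ in the cube of side $r$ centered at $z$. This function is continuous, and $f_r\to1_X$ almost everywhere as $r\to0$. For all small $r$, the intermediate value theorem gives a set of these lines, of measure bounded below, each containing a point with $f_r(z)=1/2$. Choose one such line uniformly at random, and let $z$ be the first such point on it. The law of $z$ gives mass $O(\rho^{d-1})$ to every ball of radius $\rho$.

Let $\eta_1$ be the law of a uniform point of $X$ in the cube about $z$. Define $\eta_2$ in the same way with $M\setminus X$. Both have bounded density. Both satisfy \eqref{eq:frost} with $K$ independent of $r$, because $d\ge2$. Moreover,
\[
W(\eta_1,\eta_2)\lesssim r,\qquad\eta_1(\Pi\varphi)-\eta_2(\Pi\varphi)\ge1/2.
\]
Now \eqref{eq:unif} gives $1/2\lesssim e^{-cm}+re^{Lkm}$. Letting $r\to0$ and then $m\to\infty$ yields a contradiction. \qed

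\section{Applications}\label{sec:appl}

\subsection{Finite orbits}

If $O$ is a finite $\Gamma$-invariant set, every element of $\Gamma$ permutes it. So its uniform measure $\eta_O$ is stationary. Letting $\rho\to0$ in Theorem \ref{thm:main} gives the following.

\begin{corollary}
If $\nu$ is uniformly expanding, then $W(\eta_O,\vol)\le C|O|^{-c}$ for every nonempty finite invariant set $O$.
\end{corollary}

\subsection{Proof of Theorem \ref{thm:rigid}}

(i) Let $\eta$ be ergodic and stationary. If it has no atoms, then $\beta_\eta(\rho)\to0$ as $\rho\to0$, and Theorem \ref{thm:main} gives $\eta=\vol$. Otherwise, by stationarity, its atoms of largest mass form a finite invariant set. By ergodicity, this set has full measure and is a single orbit.

(ii) Let $X$ be closed, invariant and infinite. Apply Theorem \ref{thm:main} to the uniform measure on $j$ points of $X$, with $\rho$ small. We obtain a measure on $X$ at distance $O(j^{-c})$ from $\vol$. Letting $j\to\infty$ shows that $X=M$.

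(iii) Let $\eta_n=\nu^n*\delta_x$. It suffices to prove that the mass of the largest atom of $\eta_n$ tends to $0$. Indeed, we can then apply Theorem \ref{thm:main} to $\eta_n$, with $\rho$ small depending on $n$.

The sum of the $i$ largest masses of $\eta_n$ does not increase with $n$, since $\eta_{n+1}$ is an average of rearrangements of $\eta_n$. So the $i$-th largest mass has a limit $a_i$. Suppose $a_1>0$, and let $k$ satisfy $a_1=a_k>a_{k+1}$. For large $n$, let $O_n$ be the set of the $k$ largest atoms. From
\[
\eta_{n+1}(\{y\})=\sum_g\nu(g)\,\eta_n(\{g^{-1}y\})
\]
we see that $gO_n=O_{n+1}$ for all $g\in\supp\nu$ and all $n\ge n_0$, for some $n_0$.

Let $n,n'\ge n_0$ with $O_n\ne O_{n'}$. Every $g\in\supp\nu^j$ maps $O_n\cup O_{n'}$ onto the same set $O_{n+j}\cup O_{n'+j}$. Sum Lemma \ref{lem:two} over the pairs of distinct points of $O_n\cup O_{n'}$. For all large $j$, we find that $O_{n+j}\cup O_{n'+j}$ is $c_k$-separated, where $c_k>0$ depends only on $k$ and $\nu$. So the distinct sets $O_{n+j}$ and $O_{n'+j}$ are at Hausdorff distance at least $c_k$.

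The space of compact subsets of $M$ is compact, so there can be only finitely many distinct sets $O_n$. Their union is a finite invariant set that meets $\Gamma x$. It is also invariant under the inverses of the elements of $\Gamma$, so it contains $x$. This contradicts the assumption that $\Gamma x$ is infinite. \qed

\subsection{Examples with degenerate spectrum}

Let $\nu$ be supported on $\mathrm{SL}_d(\Z)$. Suppose that the Zariski closure $G$ of $\Gamma$ is connected, simple and noncompact, and acts irreducibly on $\R^d$. For $0<k<d$, no nonzero decomposable vector in $\bigwedge^k\R^d$ is fixed by $G$. By compactness, the component of a decomposable unit vector in the sum of the nontrivial irreducible summands is bounded below. On these summands, Furstenberg's theorem gives a positive growth rate, uniformly over unit vectors \cite{BQ16}. So \eqref{eq:UE} holds on the torus $\R^d/\Z^d$.

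Our theorems therefore apply to all smooth volume-preserving perturbations of $\nu$ that are $C^1$-small. For instance, take $\Gamma=\mathrm{SU}(2,1;\Z[i])$, acting on $\mathbb C^3/\Z[i]^3$. The exponents of the linear walk are $\lambda,\lambda,0,0,-\lambda,-\lambda$, so there are zero exponents and the top exponent is not simple.

\appendix
\section{The essential spectral gap}\label{app}

The following result is essentially due to DeWitt and Dolgopyat \cite{DD}. It is the only place where we use more than $C^1$ regularity.

\begin{prop}\label{prop:gap}
If $\nu$ is uniformly expanding, then \eqref{eq:gap} holds for some $k\ge1$, some $b>0$, and the conditional expectation $\Pi$ of some finite partition.
\end{prop}

\begin{proof}
Let $\xi$ be a unit covector at $x$. Since $g$ preserves volume, $|(D_xg)^{-T}\xi|=\Jac(D_xg|\ker\xi)$. So \eqref{eq:UE} for hyperplanes gives $\sigma\in(0,1)$ and $a<1$ such that
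\[
\int|(D_xg)^{-T}\xi|^{-2\sigma}\,d\nu^{N_0}(g)\le a.
\]
Let $\Delta$ be the nonnegative Laplacian. For $u$ in the Sobolev space $H^{-\sigma}$, convexity gives
\[
\|(P^*)^{N_0}u\|_{H^{-\sigma}}^2\le(Qu,u),\qquad Q=\int g^*(1+\Delta)^{-\sigma}g_*\,d\nu^{N_0}(g).
\]
By the invariance of pseudodifferential operators under changes of variable, $Q$ has order $-2\sigma$, and its principal symbol is at most $a|\xi|^{-2\sigma}$. Fix $a'\in(a,1)$. By G\aa rding's inequality, $(Qu,u)$ is at most $a'\|u\|^2_{H^{-\sigma}}$ plus a compact quadratic form. Thus $(P^*)^{N_0}$ has essential norm less than $1$ on $H^{-\sigma}$. By duality, $P$ has essential spectral radius less than $1$ on $H^\sigma$.

Since $P$ is a contraction of $L^2$, it has no eigenvalues outside the closed unit disc, and no nontrivial Jordan blocks on the unit circle. Hence, on $H^\sigma$,
\begin{equation}\label{eq:periph}
P^m=\sum_{\lambda\in\Lambda}\lambda^m\Pi_\lambda+O(e^{-bm}),
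\end{equation}
where $\Lambda$ is a finite subset of the unit circle and each $\Pi_\lambda$ has finite rank.

Let $P\psi=\lambda\psi$ with $\lambda\in\Lambda$ and $\psi\ne0$. By strict convexity of $L^2$, we have $\psi\circ g=\lambda\psi$ for all $g\in\supp\nu$. The functions $\psi_j=(\psi/|\psi|)^j1_{\{\psi\ne0\}}$, $j\ge1$, then satisfy
\[
(P^m\varphi,\psi_j)=\lambda^{jm}(\varphi,\psi_j)
\]
for all smooth $\varphi$. Comparing with \eqref{eq:periph} shows that $\lambda^j\in\Lambda$. So there is $k\ge1$ with $\lambda^k=1$ for all $\lambda\in\Lambda$, and $P^{km}$ converges exponentially fast to $\Pi=\sum_\lambda\Pi_\lambda$.

By the mean ergodic theorem, $\Pi$ is the conditional expectation on the $\sigma$-algebra of sets invariant under $\supp\nu^k$. This $\sigma$-algebra is finite modulo null sets, because $\Pi$ has finite rank. Finally, $\|\varphi\|_{H^\sigma}\lesssim\|\varphi\|_{\Lip}$.
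\end{proof}

\end{document}
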